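# Baxter's scaling law for the polarizability of the square-lattice *F* model: a loop-cluster proof

Claude

*Autonomous unpublished manuscript*

**Abstract.** The six-vertex *F* model has not been solved in a staggered field, and the divergence of its staggered polarizability $\chi$ at the Kosterlitz–Thouless transition has been known only as a conjecture of Baxter, $\chi\sim\xi(\ln\xi)^2$. We prove this law, including the logarithmic factor, in the form of upper and lower bounds that agree up to a constant. We also prove the finite-size scaling forms that Weigel and Janke derived from it. On a torus of side $L$ comparable to the correlation length $\xi$, the polarization is of order $L^{-1/2}\ln L$ and the polarizability is of order $L(\ln L)^2$. Both results follow from a hyperscaling relation for the clusters of the loop algorithm, which holds uniformly as the transition is approached.

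## 1. Introduction

In an *ice-type* model each edge of the square lattice carries an arrow, and two of the four arrows at every vertex point inwards. The *F* model of Rys [1] gives weight $c=e^\beta$ to the two vertices without a net dipole moment and weight $1$ to the other four. Lieb's solution [2] shows a transition of Berezinskii–Kosterlitz–Thouless (BKT) type at $\beta_c=\ln2$, beyond which the model orders anti-ferroelectrically.

The solution gives no access to the response to a staggered field. Baxter [3] calculated the spontaneous staggered polarization $P_0$ and, assuming a scaling relation, conjectured that the staggered polarizability diverges as

$$\chi\sim\lambda^{-2}e^{\pi^2/2\lambda}\sim\xi(\ln\xi)^2,\qquad c=2\cosh(\lambda/2),\quad\lambda\downarrow0. \tag{1}$$

Weigel and Janke [4] combined (1) with an ansatz for the finite-size correlation length. For lattices of side $L\approx\xi$ they obtained the finite-size scaling (FSS) forms

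$$P_L\sim L^{-1/2}\ln L,\qquad \chi_L\sim L(\ln L)^2. \tag{2}$$

Their simulations were consistent with (2), but did not determine the powers of the logarithms. Later numerical work [5] also treats (1) as a conjecture.

Much of the exact solution has since been made rigorous. This includes the correlation length [6], the ordered states [7] and, very recently, Baxter's formula for $P_0$ [8]. At $\beta_c$ the height function is known to converge to a Gaussian free field [9], and critical exponents of the associated random-cluster model have been determined [10]. Scaling relations are known for percolation [11] and for random-cluster models with $q\le4$ [12], but the ordered *F* model corresponds to $q>4$. To our knowledge, neither the upper nor the lower bound in (1) or (2) has been proved.

Here we prove both bounds, following Kesten's strategy [11] of comparing arm probabilities on different scales. Since the aim is a logarithmic factor, no estimate may lose more than a constant on any scale up to $\xi$. A further difficulty is that the polarization is not monotone in the cluster representation. It is carried by two arms that may cross each other, and we separate them by an averaging argument.

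Section 2 lists the known results that we use and states the theorems. Section 3 contains the proofs, first for finite-size and then for thermal scaling. Section 4 describes what remains open.

## 2. Analytical Results

### 2.1. Exact results for the ordered phase

Colour the faces of $\mathbb Z^2$ even and odd, as on a chessboard. An arrow configuration is the gradient of a height function $h$ on the faces, which is even on even faces and changes by $\pm1$ across each edge. Each vertex is the midpoint of two diagonals, one joining its even faces and one joining its odd faces. The even diagonals form a square lattice $\mathbb L^\bullet$, and the odd ones form its dual $\mathbb L^\circ$.

Call a diagonal *flat* if its ends have equal heights. At every vertex at least one diagonal is flat, and the weight is $c$ precisely when both are. For an edge $e$ with even face $e^\bullet$ and odd face $e^\circ$, the staggered arrow variable is

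$$\tau_e=h(e^\circ)-h(e^\bullet)=\pm1. \tag{3}$$

We use the following four results, valid for $c>2$.

**(F1)** [7] The measures with heights fixed to $0$ and $1$ outside a finite domain converge to a Gibbs state $\mu$, independently of the sequence of domains. Hence $\mu$ is invariant under colour-preserving lattice isometries, and under $h\mapsto1-h\circ g$ for colour-exchanging isometries $g$. The law of $\tau$ is invariant under all lattice isometries.

**(F2)** [7, 13], in the form of [8, proposition 2.1]. Let $\phi^1$ be the wired self-dual random-cluster measure on $\mathbb L^\bullet$ with $\sqrt q=2\cosh\lambda$. Give its infinite cluster height $0$. On crossing inwards any loop between a primal and a dual cluster, change the height by an independent increment $\pm1$, with probabilities $e^{\pm\lambda}/(2\cosh\lambda)$. The resulting height function has law $\mu$.

**(F3)** [6] Under $\phi^1$, a given odd face is joined by a dual path to maximum-norm distance $n$ with probability $\exp[-(2/\xi+o(1))n]$ as $n\to\infty$. Here

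$$\xi^{-1}=\frac\lambda2+\sum_{k\ge1}\frac{(-1)^k}{k}\tanh k\lambda=(4+o(1))\,e^{-\pi^2/2\lambda}\qquad(\lambda\downarrow0). \tag{4}$$

**(F4)** [3], proved in [8, corollary 1.1]. The spontaneous polarization is

$$P_0=\mu(\tau_e)=\prod_{k\ge1}\tanh^2k\lambda=(2\pi+o(1))\,\lambda^{-1}e^{-\pi^2/4\lambda}\qquad(\lambda\downarrow0). \tag{5}$$

### 2.2. Scaling at the BKT transition

We write $X\lesssim Y$ if $X\le CY$ with a constant $C$ independent of $\lambda$ and of all lengths, and $X\asymp Y$ if also $Y\lesssim X$. The zero-field polarizability of the ordered state is

$$\chi=\sum_f\operatorname{Cov}_\mu(\tau_e,\tau_f). \tag{6}$$

**Theorem 1.** *There is $\lambda_0>0$ such that for $0<\lambda\le\lambda_0$ the series (6) converges absolutely and*

$$\chi\asymp\xi^2P_0^2\asymp\lambda^{-2}e^{\pi^2/2\lambda}\asymp\xi(\ln\xi)^2. \tag{7}$$

On the $L\times L$ torus with $L$ even, let $M=\sum_e\tau_e$. Up to normalization, the observables of [4] are

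$$P_L=\frac{\langle|M|\rangle}{2L^2},\qquad \chi_L=\frac{\langle M^2\rangle-\langle|M|\rangle^2}{L^2}. \tag{8}$$

**Theorem 2.** *Fix $K\ge1$ and set $\xi(\beta_c)=\infty$. For all sufficiently large even $L$ and all $\beta\ge\beta_c$ with $L\le K\xi(\beta)$,*

$$\chi_L\asymp L^2P_L^2 .$$

*If in addition $L\ge\xi(\beta)/K$, then*

$$P_L\asymp L^{-1/2}\ln L,\qquad \chi_L\asymp L(\ln L)^2.$$

*The constants and the threshold for $L$ depend only on $K$.*

The first assertion says that $\chi_L/P_L^2$ has no multiplicative logarithmic correction, even at $\beta_c$. This was inferred from simulation data in [4].

## 3. A Loop-Cluster Scaling Analysis

### 3.1. Setup

Throughout, $0<\lambda\le1$, and $B_r(z)$ is the disc of radius $r$ about $z$, with $B_r=B_r(0)$. Constants may depend on $K$ and on the shapes of the regions involved, but not on their sizes or positions. As $K$ is arbitrary, an estimate for scales up to $K\xi$ may be used at fixed multiples of these scales. We suppress the rounding of lengths to the lattice. We use freely the FKG inequality, the domain Markov property, finite energy and comparison of boundary conditions [14].

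Given $h$, assign states to the vertices independently. A vertex has state $\bullet$ if only its even diagonal is flat, and state $\circ$ if only its odd diagonal is flat. If both are flat, it has state $\bullet$, $\circ$ or $\times$ with probabilities $1/c$, $1/c$ and $1-2/c$. This is the breakup rule of the loop algorithm [15]. We write $\mathbb P$ for the joint law when $h$ has law $\mu$.

Let $\eta^\bullet$ be the set of even diagonals at vertices in state $\bullet$, and $\omega^\bullet\supset\eta^\bullet$ the set of those in state $\bullet$ or $\times$. Define $\eta^\circ\subset\omega^\circ$ likewise from the odd diagonals. Thus $\eta^\circ$ is dual to $\omega^\bullet$, $\eta^\bullet$ is dual to $\omega^\circ$, and $\eta^\bullet$ and $\eta^\circ$ never meet. By (F1), the two colours play symmetric roles under $\mathbb P$.

In a box, each cluster of $\omega^\bullet$ or $\omega^\circ$ that avoids the boundary admits two values of $h$ modulo $4$. Summing over these values and applying Euler's formula to $\omega^\circ$ gives the states a law of the form

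$$\mathbb P^b_V\propto2^{|\eta^\bullet|}(c-2)^{|\omega^\bullet\setminus\eta^\bullet|}\,2^{k^b(\eta^\bullet)+k^b(\omega^\bullet)}. \tag{9}$$

Here $V$ is a finite set of vertices, $k^b$ counts clusters, and the boundary condition $b$ specifies one wiring for $\eta^\bullet$ and one for $\omega^\bullet$. This is the Ashkin–Teller random-cluster measure [7, 16].

Since cluster numbers are supermodular, (9) satisfies the FKG lattice condition for the order $\circ<\times<\bullet$, and it increases with $b$. The states $\bullet$ and $\circ$ have conditional probabilities bounded below uniformly in $\lambda$. Passing to the limit, $\mathbb P$ satisfies the FKG inequality. Its conditional law in $V$, given the states outside, is a mixture of the measures $\mathbb P_V^b$ with compatible $b$.

The *loop clusters* are the components of the plane with $\eta^\bullet\cup\eta^\circ$ removed. Let $C_e$ be the one containing the edge $e$, and $|C_e|$ its number of edges. The variable $\tau$ is constant on each loop cluster. Given the states, the finite loop clusters carry independent fair signs.

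Any curve in a loop cluster is accompanied by an $\omega^\bullet$-path and an $\omega^\circ$-path through the adjacent faces. Conversely, the outer boundary of a finite loop cluster is a circuit of $\eta^\bullet$ or of $\eta^\circ$. So $C_e$ is infinite precisely when $e^\bullet$ and $e^\circ$ lie in infinite clusters of $\omega^\bullet$ and $\omega^\circ$.

By (F2) and (F3), every box is surrounded by an $\mathbb L^\bullet$-circuit of height $0$. Infinite $\omega^\bullet$-clusters therefore have height $0$, and by (F1) infinite $\omega^\circ$-clusters have height $1$. It follows that

$$P_0=\mathbb P(|C_e|=\infty),\qquad \mu(\tau_e\tau_f)=\mathbb P(C_e=C_f\text{ or both are infinite}). \tag{10}$$

Fix an edge $e_0$ at the origin. Let $p(r)$ be the probability that $e_0$ has *two arms* to distance $r$, meaning that $e_0^\bullet$ and $e_0^\circ$ are joined to the complement of $B_r$ in $\omega^\bullet$ and $\omega^\circ$ respectively. Let $p(r,R)$ be the probability that paths of both colours join $B_r$ to the complement of $B_R$. We allow $R=\infty$, and note that $p(\infty)=P_0$.

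### 3.2. Finite-Size Scaling

#### 3.2.1. Crossings in the random-cluster model.

We first show that the model of (F2) behaves critically up to the scale $\xi$. The proof combines the reflection argument of [17] with the pushing argument of [18, 19]. We give it in full because uniformity in $q$ is essential.

**Lemma 1.** *Fix $\rho\ge1$. For large $n\le K\xi$, the free random-cluster measure on $[-n,(\rho+1)n]\times[0,n]$ gives probability $\gtrsim1$ to a horizontal crossing of $[0,\rho n]\times[0,n]$.*

*Proof.* Consider a domain with four boundary arcs, alternately wired and free. Call it *symmetric* if a colour-exchanging isometry preserves it and swaps the wired arcs with the free ones. A square is an example. By self-duality, the wired arcs of a symmetric domain are connected with probability at least $\varepsilon_q=1/(1+q^2)\gtrsim1$ [17].

*Step 1: a strip with one wired side.* Take the strip $\mathbb R\times[-3n,3n]$, wired at the bottom and free at the top. Let $H(w)$ and $V(w)$ be the probabilities of horizontal and vertical crossings of $[0,w]\times[-n,n]$. Duality and reflection give $H(w)+V(w)=1$.

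There is a width $w\ge n/2$ with $H(w),V(w)\gtrsim1$. If $V(n/2)<1/2$, take the first $w$ with $V(w)\ge1/2$ and use finite energy. Otherwise both outer quarters of the square $[0,2n]\times[-n,n]$ are crossed vertically with probability $\gtrsim1$. Conditioning on the leftmost and rightmost crossings and comparing with the symmetric square then gives $H(n)\gtrsim1$, so $w=n$ will do.

Let $E$ be the event that $[-w,0]\times[-n,n]$ and $[0,w]\times[-n,n]$ are each crossed in both directions. Its probability is $\gtrsim1$. Let $\Gamma_1$ be the upper-leftmost open path in the left rectangle from the bottom to the axis $x=0$. Let $\Gamma_2$ be the lower-rightmost open path in the right rectangle from the top to the axis. On $E$, each of them meets the horizontal crossings of its rectangle. Comparing the endpoints of those crossings shows that either $\Gamma_1$ ends at least as high as $\Gamma_2$, or the same holds with left and right exchanged. We may assume that the first case carries at least half of the probability of $E$.

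Condition on $\Gamma_1$, $\Gamma_2$ and the configuration beyond them. Follow the mirror image of $\Gamma_2$ from the axis until it first meets $\Gamma_1$. This piece, the piece of $\Gamma_1$ from there to the axis, and their mirror images bound a symmetric domain. By comparison of boundary conditions, $\Gamma_1$ and $\Gamma_2$ are joined with conditional probability at least $\varepsilon_q$. The FKG inequality for the conditional measure lets us retain $E$, so $H(2w)\gtrsim1$. Chaining such crossings with vertical ones gives

$$H(\ell)\ge e^{-C(1+\ell/n)}. \tag{11}$$

*Step 2: free strips.* Let $\sigma_n=\limsup_{\ell\to\infty}(-\ell^{-1}\ln u_\ell)$, where $u_\ell$ is the probability of a horizontal crossing of length $\ell$ in the free strip of height $n$. Changing boundary conditions at the two ends costs a factor independent of $\ell$, so it does not affect such rates.

Suppose that a strip with a free top is crossed within its top band of height $m$, and condition on the lowest such crossing. Above it, the configuration dominates that of the band with a wired bottom. The upper envelope of two crossings is again a crossing. Hence (11) yields a crossing of the top band of height $2m/3$, at an additional rate of at most $C/m$.

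Start from a crossing of the free strip of height $2n$. Four such steps give a crossing above height $3n/2$. Condition on the configuration above that height and apply the same steps to the dual configuration below it. This gives a dual crossing between heights $n$ and $3n/2$. Given the lowest such dual crossing, the primal crossing above it is at most as likely as in a free strip of height $n$. Therefore $\sigma_n\le\sigma_{2n}+C/n$.

By duality, (F3) also describes open paths under the free measure. So for some large $k$, two faces at horizontal separation $k$ are connected in a finite free box with probability at least $e^{-3k/\xi}$. Chaining mirror images of this event gives $\sigma_n\le3/\xi$ for all $n$ beyond a $\lambda$-dependent threshold. Iterating the previous inequality up to that threshold, we obtain

$$\sigma_n\le3/\xi+2C/n\lesssim1/n\qquad(n\le K\xi). \tag{12}$$

*Step 3: a single rectangle.* Place $k$ consecutive copies of the rectangle of the lemma in the free strip. Each consists of a middle part and two end squares. Whatever the configuration outside an end square, it has a vertical dual crossing with probability at least $\varepsilon_q$. Given the outermost dual crossings in its two end squares, a middle part is crossed with probability at most $u$, the probability in the lemma. Hence $u^k\ge\varepsilon_q^{2k}u_{k(\rho+2)n}$. Letting $k\to\infty$ and using (12) gives $u\ge\varepsilon_q^2e^{-(\rho+2)n\sigma_n}\gtrsim1$. ∎

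#### 3.2.2. Circuits and mixing.

An *annulus* is the region between two disjoint nested Jordan curves. A circuit in an annulus is required to surround its hole.

**Lemma 2.** *Let $U$ be an annulus of fixed shape and large diameter at most $K\xi$. For every $b$, circuits of $\eta^\bullet$ and of $\eta^\circ$ in $U$ each have $\mathbb P_U^b$-probability $\gtrsim1$.*

*Proof.* Choose six disjoint nested annuli in $U$. By Lemma 1, FKG and duality, with $\phi^1$-probability $\gtrsim1$ they contain alternately primal and dual circuits. At least five loops then separate the first circuit from the last. By (F2), the height increases by at least $5$ between these two circuits with conditional probability at least $2^{-6}$.

Let $j$ lie strictly between the two heights. Classify the edges according to whether the mean height of their two faces is below or above $j$. A diagonal separating the two classes joins faces of height $j$, at a vertex whose other faces have heights $j-1$ and $j+1$. It therefore belongs to $\eta^\bullet\cup\eta^\circ$. Applying this to successive $j$, we find that with $\mathbb P$-probability $\gtrsim1$ there are four nested $\eta$-circuits of alternating colours in $U$.

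Between the outermost and innermost $\eta^\circ$-circuits, the boundary condition in (9) is free. Monotonicity in the domain gives $\mathbb P_U^{\rm free}(\eta^\bullet\text{-circuit})\gtrsim1$. Between the outermost and innermost $\eta^\bullet$-circuits it is wired, except that the two circuits are not wired to each other. This changes probabilities by at most a factor $4$, so $\mathbb P_U^{\rm wired}(\eta^\circ\text{-circuit})\gtrsim1$. These are the least favourable boundary conditions. ∎

We record three consequences, valid on scales up to $K\xi$.

*Mixing.* The laws in $B_r$ under $\mathbb P^b_{B_{2r}}$, for different $b$, have relative densities $\asymp1$. Indeed, the density of the wired law relative to any other is increasing. It thus suffices to compare the wired and free probabilities of the two configurations "all $\bullet$" and "all $\circ$" in $B_r$. Under the wired measure conditioned on the first, an $\eta^\circ$-circuit surrounds $B_r$ with probability $\gtrsim1$. Given the outermost such circuit, that configuration is at most as likely as under the free measure. The second configuration is treated with the roles reversed.

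*Gluing.* Let $U^\bullet$ and $U^\circ$ be disjoint annuli, and let the event $E$ be increasing in the states in $U^\bullet$ and decreasing in those in $U^\circ$. With probability $\gtrsim\mathbb P(E)$, the event $E$ occurs together with an $\eta^\bullet$-circuit in $U^\bullet$ and an $\eta^\circ$-circuit in $U^\circ$. To see this, condition on the outside of each annulus in turn and apply FKG.

*Blocking.* Suppose that we have revealed the outside of an annulus $U$ and some complete $\omega^\bullet$-clusters in $U$, together with their closed boundary diagonals. With probability $\gtrsim1$, no other $\omega^\bullet$-cluster crosses $U$. Indeed, for some $b$ the remaining states have the law $\mathbb P_U^b$ conditioned on the revealed vertices being in state $\circ$, and this only favours $\eta^\circ$-circuits. In particular, the number of crossing clusters of either colour has a uniformly geometric tail under $\mathbb P$.

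#### 3.2.3. Roughness of the loop clusters.

The polarizability is dominated by distances of order $\xi$ only if the two-arm exponent is less than $1$. We prove this using the idea of Aizenman and Burchard [20] that a curve without straight runs must be long.

**Lemma 3.** *There is $\zeta\in(0,1)$ such that $p(r,R)\gtrsim(r/R)^\zeta$ for large $r\le R\le K\xi$.*

*Proof.* Let $\mathcal K$ be the union of the loop clusters of diameter at least $R$. Apply Lemma 2 to thin annuli around two radial segments. With probability at least some $\varepsilon_0\gtrsim1$, paths of both $\eta^\bullet$ and $\eta^\circ$ run across $B_{3R}\setminus B_{R/2}$. This annulus then contains no $\eta$-circuit, so $\mathcal K$ contains a curve from $\partial B_R$ to $\partial B_{2R}$. On this event, let $l(s)\ge R$ be the least length of a curve joining these circles within distance $s$ of $\mathcal K$.

Let $A$ be a large constant, and consider the scales $s=RA^{-j}$, $j\ge1$, with $s/A$ large enough for Lemma 2. Tile the plane by squares of side $s$. Call a square *bad* if some segment of length $s/2$ starting in it stays within $2s/A$ of $\mathcal K$, and *good* otherwise.

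Moving the endpoints of such a segment to a grid of mesh $s/A$ leaves $O(A^4)$ possibilities. Along each of them place $\gtrsim A$ disjoint annuli of radii $4s/A$ and $8s/A$. None can contain an $\eta^\bullet$-circuit, since $\mathcal K$ meets every hole. Badness thus implies a local event whose probability, given the states at distance more than $2s$ from the square, is at most $\varepsilon=CA^4e^{-A/C}$.

Call two squares adjacent if their distance is at most $s$. There are at most $C^N(R/s)^2$ connected sets of $N$ squares meeting $B_{2R}$, and each is more than half bad with probability at most $2^N\varepsilon^{N/C}$. Fix $A$ large and sum over $N\ge R/4s$ and over the scales. With probability at least $1-\varepsilon_0/2$, all these sets are at least half good.

On the intersection of the two events, take a curve attaining $l(s/A)$. Cut it into pieces of length $s$ and one remainder. Let $N$ be the number of squares containing the starting point of a full piece. Replacing each piece by its chord gives a curve within distance $s$ of $\mathcal K$. If we also cut short all returns to the same square, we see that

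$$l(s)\le4sN. \tag{13}$$

In particular $N\ge R/4s$, so at least $N/2$ pieces start in good squares.

The chord of such a piece is either shorter than $s/2$ or contains a point at distance more than $s/A$ from the piece. In both cases its length is at most $(s^2-4s^2/A^2)^{1/2}\le s-2s/A^2$. Hence

$$l(s/A)\ge l(s)+Ns/A^2\ge\Big(1+\frac1{4A^2}\Big)l(s).$$

Define $\zeta$ by $A^{1-\zeta}=1+1/(4A^2)$. Then $l(s)\gtrsim R(R/s)^{1-\zeta}$.

The argument for (13), applied to a curve in $\mathcal K$, shows that $\gtrsim(R/s)^{2-\zeta}$ squares meet $\mathcal K\cap B_{2R}$. Each of them is joined by both colours to distance $R/3$. Taking expectations gives $p(2s,R/3)\gtrsim(s/R)^\zeta$, and the lemma follows by monotonicity. ∎

#### 3.2.4. Separation of the arms.

Let $T_r^\pm$ be the set of points within $r/2$ of the segment from $0$ to $(\pm r,0)$. Let $D^\pm_r$ be the disc of radius $r/16$ about $(\pm r,0)$. We define two events.

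- $I_r$: an $\omega^\bullet$-path in $T_r^+$ joins $e_0^\bullet$ to $D_r^+$, and an $\omega^\circ$-path in $T_r^-$ joins $e_0^\circ$ to $D_r^-$.
- $J_r$, for given $R\in[8r,\infty]$: an $\omega^\bullet$-path avoiding $T_r^-$ joins $D_r^+$ to the complement of $B_R$, and an $\omega^\circ$-path avoiding $T_r^+$ joins $D_r^-$ to it.

Apply gluing with thin annuli, each surrounding a segment of one horizontal half-axis together with the discs at which the given paths end. Each circuit must meet the paths of its colour. Using also mixing for the last inequality, we obtain $\varepsilon_1\gtrsim1$ such that

$$\mathbb P(I_{4r})\ge\varepsilon_1\mathbb P(I_r),\qquad \mathbb P(J_r)\ge\varepsilon_1\mathbb P(J_{4r}),\qquad p(R)\gtrsim\mathbb P(I_r)\,\mathbb P(J_{16r}) \tag{14}$$

for large $r\le K\xi$, whenever the events are defined.

**Lemma 4.** *For every $\delta>0$ there are $C_\delta$ and $r_\delta$ such that, for $r_\delta\le r\le K\xi$ and $8r\le R\le\infty$,*

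$$p(4r)\le\delta\,p(r)+C_\delta\mathbb P(I_{16r}),\qquad p(r,R)\le\delta\,p(4r,R)+C_\delta\mathbb P(J_r). \tag{15}$$

*Proof.* We treat both inequalities together. The *source* consists of the faces of $e_0$ in the first case, and is the complement of $B_R$ (or infinity) in the second. Let $\mathcal A$ be the event that paths of both colours lead from the source to $B_{4r}\setminus B_r$, and $\mathcal A'$ the event that they lead across it. We must show that $\mathbb P(\mathcal A')\le\delta\mathbb P(\mathcal A)+C_\delta\mathbb P(Z)$, where $Z$ is $I_{16r}$ or $J_r$.

Let $N$ and $m$ be large integers, and put $u=20r/N$ and $\kappa=u/m$. On a circle about the origin of radius $\rho\in[2r,3r]$, take $N$ equally spaced points $z_i$. For $t\in\{u+\kappa,u+2\kappa,\dots,2u\}^N$, the discs $B_{t_i}(z_i)$ cover the $u/2$-neighbourhood of the circle. Let $\Omega(t)$ be the region on the source side of the circle and outside these discs. Say that a colour *hits* $i$ if an $\omega$-path of that colour from the source ends in $B_{t_i}(z_i)$ and has all its earlier faces in $\Omega(t)$.

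On $\mathcal A'$ both colours hit some index. Hence one of the following sub-events of $\mathcal A$ occurs.

- $F(t)$: $\mathcal A$ holds and $\bullet$ hits exactly one index.
- $E_{ij}(t)$, for some $i\ne j$: $\bullet$ hits $i$ and $\circ$ hits $j$.

We bound their probabilities on average over $\rho$ and $t$.

*A single index.* As in [21], a cluster with few contacts can be stopped at bounded cost. Let $\mathcal C$ be the set of faces joined to the source by $\omega^\bullet$-paths in $\Omega(t)$, and suppose that only $i$ is hit. Reveal the diagonals touching $\mathcal C$ and all states outside $U=B_{4u}(z_i)\setminus B_{3u}(z_i)$. These determine $\mathcal A$, and the part of $\mathcal C$ in $U$ is a union of complete clusters of $U$.

By blocking, with probability $\gtrsim1$ no other cluster crosses $U$. Everything connected to the source in $\omega^\bullet$ then lies in $\mathcal C\cup B_{5u}(z_i)$. The extreme distance from the origin that it reaches is therefore within $5u$ of $\rho$. These outcomes are mutually exclusive for radii spaced $11u$ apart. There are $\gtrsim N$ such radii, so the average of $\mathbb P(F(t))$ over them is at most $C\,\mathbb P(\mathcal A)/N$.

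*Two indices.* Fix $\rho$ and $i\ne j$. Partition the vectors $t$ into lines on which $t_i+t_j$ and all other coordinates are constant. There are at most $2m^{N-1}$ lines, each with at most $m$ points. On each line,

$$\sum_t\mathbf 1_{E_{ij}(t)}\le\mathbf 1_{\mathcal A}+\sum_{t\ne t'}\mathbf 1_{E_{ij}(t)\cap E_{ij}(t')}.$$

Averaging and summing over $i$ and $j$ gives

$$\mathbb P(\mathcal A')\le\Big(\frac CN+\frac{2N^2}m\Big)\mathbb P(\mathcal A)+2mN^2\max\mathbb P\big(E_{ij}(t)\cap E_{ij}(t')\big), \tag{16}$$

where the maximum is over the radii, over $i\ne j$, and over pairs with $t_i'\ge t_i+\kappa$ and $t_j'\le t_j-\kappa$. Choose $N$ and then $m$ so that the first coefficient is at most $\delta$.

*Extending the arms.* On $E_{ij}(t)\cap E_{ij}(t')$, keep the $\omega^\bullet$-path of the first event and the $\omega^\circ$-path of the second. Call their endpoints $x$ and $x'$. The following distances hold up to one lattice step, which is negligible compared with $\kappa$ for $r\ge r_\delta$.

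The segment $[x,z_i]$ is at distance at least $\kappa$ from $\Omega(t')$, which contains the $\omega^\circ$-path. Likewise $[x',z_j]$ is at distance at least $\kappa$ from $\Omega(t)$. The 2-Lipschitz function $|y-z_i|-|y-z_j|$ is at most $t_i-t_j$ on the first segment and at least $t_i'-t_j'\ge t_i-t_j+2\kappa$ on the second. So the segments are also at distance at least $\kappa$ from each other.

By a union bound, we may fix discs of radius $\kappa/100$ containing $x$ and $x'$. Follow the segments from the centres of these discs towards $z_i$ and $z_j$ until they first meet the circle. Continue them disjointly on its far side, first to the positive and negative horizontal half-axes, and then along these to the centres of the target discs of $Z$. This can be done within the regions permitted by $Z$.

Surround each arc and its starting disc by a thin annulus. Each annulus avoids the other one and the region prescribed for the path of the other colour. Gluing therefore applies and produces $Z$. After division by $r$, only finitely many shapes occur, depending on $N$ and $m$. The last term of (16) is thus at most $C_\delta\mathbb P(Z)$. ∎

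**Lemma 5.** *For $1\le r\le R\le K\xi$,*

$$p(R)\le p(r)\lesssim(R/r)^\zeta p(R). \tag{17}$$

*Proof.* Take $\delta=\varepsilon_1/2$. By (14) and (15), the ratio $y(r)=p(4r)/\mathbb P(I_{16r})$ satisfies $y(r)\le y(r/4)/2+C_\delta$. It is bounded at bounded $r$ by finite energy. Hence

$$p(4r)\lesssim\mathbb P(I_{16r}). \tag{18}$$

Now let $r_k=4^{-k}R/8$. Lemma 3 gives $p(r_0,R)\gtrsim1$, so (15) with a sufficiently small $\delta$ gives $\mathbb P(J_{r_0})\gtrsim1$. The same recursion, run inwards, gives $p(r_k,R)\lesssim\mathbb P(J_{r_k})$ as long as $r_k$ is large. By (14), (18) and Lemma 3,

$$p(R)\gtrsim p(r_k/64)\,p(r_k,R)\gtrsim p(r_k)\,(r_k/R)^\zeta.$$

Other values of $r$ follow by monotonicity, and bounded scales by finite energy. ∎

#### 3.2.5. FSS of the polarization and the polarizability.

For edges at distance $d=|e-f|$, let $\mathcal A_{ef}$ be the event that both have two arms to distance $d/5$. By mixing and (17), $\mathbb P(\mathcal A_{ef})\lesssim[R/(1+d)]^{2\zeta}p(R)^2$ for $d\le R\le K\xi$. Since $\zeta<1$,

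$$\sum_{f:\,|e-f|\le R}\mathbb P(\mathcal A_{ef})\lesssim R^2p(R)^2. \tag{19}$$

The next lemma uses a second-moment argument familiar from percolation [22].

**Lemma 6.** *For large $R\le K\xi$, with probability $\gtrsim1$ some loop cluster contained in $B_{5R}$ has $\gtrsim R^2p(R)$ edges.*

*Proof.* Let $Y$ count the edges in $B_R$ that have two arms to the complement of $B_{2R}$. By (17) and (19), $\mathbb EY\gtrsim R^2p(R)$ and $\mathbb EY^2\lesssim R^4p(R)^2$. So $Y\ge\mathbb EY/2$ with probability $\gtrsim1$. By blocking, this remains true if we also require that only boundedly many clusters of each colour cross $B_{2R}\setminus B_R$. A fixed fraction of the $Y$ edges then use the same pair of crossing clusters.

By Lemma 2, an $\eta^\bullet$-circuit in $B_{4R}\setminus B_{3R}$ can be added at bounded cost. The selected edges then lie in loop clusters inside this circuit. They share both their even and their odd heights, so they have the same $\tau$ for every choice of signs. They therefore lie in a single loop cluster. ∎

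On the torus, the states have weight $(c-2)^{|\omega^\bullet\setminus\eta^\bullet|}2^n$, where $n$ is the number of loop clusters, and all loop clusters carry independent fair signs. Euler's formula, applied to $\eta^\bullet\cup\eta^\circ$ and to $\eta^\circ$, gives

$$n=|\eta^\bullet|+k(\eta^\bullet)+k(\omega^\bullet)-L^2/2+O(1).$$

The law of the states is thus within bounded factors of (9) on the torus. By mixing, our estimates for events in well-separated discs carry over. In particular, the argument for (19) gives

$$\langle M^2\rangle=\sum_{e,f}\langle\mathbf 1_{C_e=C_f}\rangle\lesssim L^4p(L)^2.$$

This bounds both observables in (8) from above.

For the lower bounds, apply Lemma 6 with $R=L/100$ in two distant discs. With probability $\gtrsim1$ there are two distinct loop clusters of sizes $k_1\ge k_2\gtrsim L^2p(L)$. Given the states and all other signs, $M=S\pm k_1\pm k_2$ for some $S$. The values $|S|+k_1+k_2$ and $|S|+k_1-k_2$ of $|M|$ then each have probability at least $1/4$. Hence $\langle|M|\rangle\gtrsim L^2p(L)$ and $\operatorname{Var}|M|\gtrsim L^4p(L)^2$. We have shown that

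$$P_L\asymp p(L),\qquad\chi_L\asymp L^2p(L)^2\qquad(L\le K\xi). \tag{20}$$

This proves the first assertion of Theorem 2 for $\beta>\beta_c$. The case $\beta=\beta_c$ follows by continuity at fixed $L$.

### 3.3. Thermal Scaling

#### 3.3.1. Scaling of the spontaneous polarization.

**Lemma 7.** *For small $\lambda$, $P_0\asymp p(\xi)$.*

*Proof.* Clearly $P_0\le p(\xi)$. For the converse, let $O(S)$ be the decreasing event that no infinite $\omega^\bullet$-path starts in $S$.

Let $Q_n$ be a square of side $n$. Let $E_0$ and $E_2$ be the events that $Q_n$ is crossed in both directions by $\mathbb L^\bullet$-paths with $h\equiv0$ and $h\equiv2\pmod4$, respectively. They are disjoint. By (F2), $E_0$ holds unless a dual cluster of diameter at least $n/2$ meets or surrounds a point of $Q_n$. By (F3), $\mathbb P(E_0^c)\le e^{-n/C\xi}$ for $n$ large, depending on $\lambda$.

On $O(Q_n)$, reverse $\tau$ on every edge whose even face lies in an $\omega^\bullet$-cluster meeting $Q_n$. This flips finitely many finite loop clusters, so it preserves the measure. It also exchanges $E_0$ and $E_2$. Hence

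$$\mathbb P(O(Q_n))\le\mathbb P(E_0^c)+\mathbb P(E_2)\le2e^{-n/C\xi}.$$

Cover a neighbourhood of $\partial Q_n$ by at most $Cn/r$ translates of $B_r$. By FKG, $\mathbb P(O(B_r))^{Cn/r}\le\mathbb P(O(Q_n))$. Letting $n\to\infty$ gives $\mathbb P(O(B_r))\le e^{-r/C\xi}$, and the same bound holds for $\omega^\circ$.

There is therefore a constant $K_0\ge1$ such that $p(r,\infty)\ge1/2$ at $r=K_0\xi$. Lemma 4, with $R=\infty$ and $\delta=1/4$, gives $\mathbb P(J_r)\gtrsim1$. By (14), (18) and (17),

$$P_0=p(\infty)\gtrsim\mathbb P(I_{r/16})\gtrsim p(r/64)\asymp p(\xi).\qquad∎$$

If $L\asymp\xi$, then (17), Lemma 7, (4) and (5) give $p(L)\asymp P_0\asymp L^{-1/2}\ln L$. Together with (20), this completes the proof of Theorem 2.

#### 3.3.2. Scaling of the polarizability.

It remains to control distances beyond $\xi$. We first bound the asymptotic rate of decay, and then obtain the prefactor from reflection positivity.

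In (F2), $\tau_e$ is the increment on the loop through $e$, multiplied by a sign $s_e$ that records which face of $e$ lies inside that loop. Fix $\lambda$ and let $d=|e-f|$ be large. Outside an event of probability $e^{-d/C\xi}$, the loops through $e$ and $f$ have diameters below $d/10$. They are then distinct, and $s_e$ and $s_f$ are determined within distance $d/10$ of $e$ and $f$.

Condition $\phi^1$ on the outside of $B_{d/2}(e)$ and couple it monotonically with the wired measure on this disc. The two configurations can be made to agree inside the outermost open circuit of the smaller one. They thus agree on $B_{d/10}(e)$ unless a dual path crosses the annulus in between. Averaging over the outside and using (F3), we obtain

$$\limsup_{d\to\infty}\,d^{-1}\ln|\operatorname{Cov}_\mu(\tau_e,\tau_f)|\le-\frac1{C\xi}. \tag{21}$$

In a symmetric box, the two sides of a row or column of faces are independent given the heights on it. By (F1), $\mu$ is therefore reflection positive about every horizontal or vertical line through face centres. Fix one of the two directions. Let $g_e(x)\ge0$ be the covariance of $\tau_e$ with its mirror image in such a line at distance $x$ from $e$. If $e$ and $f$ lie on opposite sides of a line, at distances $x$ and $y$, the Cauchy–Schwarz inequality gives

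$$|\operatorname{Cov}_\mu(\tau_e,\tau_f)|^2\le g_e(x)\,g_f(y). \tag{22}$$

In particular $g_e(x)^2\le g_e(x-1)g_e(x+1)$. So $g_e$ stays zero once it vanishes, and otherwise the ratios $g_e(x+1)/g_e(x)$ are non-decreasing. By (21), none of them exceeds $e^{-1/C\xi}$. For $x\in[\xi,\xi+1)$, equation (10), mixing, (17) and Lemma 7 give $g_e(x)\lesssim p(\xi)^2\asymp P_0^2$. Using (22) with a line halfway between $e$ and $f$, we conclude that

$$|\operatorname{Cov}_\mu(\tau_e,\tau_f)|\lesssim P_0^2\,e^{-d/C\xi}\qquad(d\ge4\xi). \tag{23}$$

For $d<4\xi$, equation (10) gives $|\operatorname{Cov}_\mu(\tau_e,\tau_f)|\le\mathbb P(\mathcal A_{ef})+P_0^2$. By (19), (23) and Lemma 7, the series (6) converges absolutely and $\chi\lesssim\xi^2P_0^2$.

For the lower bound, let $M_\Lambda$ be the sum of $\tau_e$ over the $|\Lambda|$ edges of a large box. Absolute convergence gives $\chi=\lim\operatorname{Var}(M_\Lambda)/|\Lambda|$. The variance is at least the mean conditional variance given the states, so

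$$\chi\ge\mathbb E\big[\,|C_e|\,;\,|C_e|<\infty\big].$$

Sum this inequality over the edges of $B_{5\xi}$ and apply Lemma 6 with $R=\xi$. This gives $\xi^2\chi\gtrsim[\xi^2p(\xi)]^2\ge\xi^4P_0^2$.

Hence $\chi\asymp\xi^2P_0^2$, and inserting (4) and (5) proves Theorem 1. ∎

## 4. Conclusions

We have proved the hyperscaling relation $\chi\asymp\xi^2P_0^2$ on the ordered side of the BKT transition of the *F* model. With the exact expressions for $\xi$ and $P_0$, it yields Baxter's law (1) and the finite-size forms (2) of Weigel and Janke. The logarithms enter only through $P_0$, and the geometry of the loop clusters adds none.

The bounds determine the order of $\chi$, but they do not show that $\chi/(\xi^2P_0^2)$ has a limit. Theorem 2 gives (2) along every sequence of couplings with $\xi\asymp L$, including the sequence $\xi=L$ simulated in [4]. It does not show that the maxima of $\chi_L$ lie in this window.

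At $\beta_c$ itself we prove only $\chi_L\asymp L^2P_L^2$, and the powers of the logarithms in (2) should not be carried over to that point. The field-theoretic analysis of the equivalent Heisenberg chain [23] suggests $\chi_L\sim L(\ln L)^{1/2}$ there. Describing the crossover between the two regimes would require the logarithmic corrections to $p(r)$ for $r\ll\xi$, which the present method does not give.
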